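\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\di}{\mathsf{d}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\ax}{\mathsf{a}}
\newcommand{\Fin}{\mathsf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\de}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\textbf{The canonical measure of geodesically complete Busemann spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

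\begin{document}
\maketitle

\begin{abstract}
This paper is devoted to the \emph{canonical measure} $\mu=\sum_k\Ha^k\llcorner\X^k$ of a locally compact, geodesically complete space $\X$ which is non-positively curved in the sense of Busemann, $\X^k$ being the set of points of local dimension $k$. We prove that:
\begin{itemize}
\item[i)] $\mu$ is locally finite,
\item[ii)] $\mu$ is continuous under Gromov--Hausdorff convergence,
\item[iii)] $\mu$ is carried by an open union of DC manifolds, on which lengths are given by a Finsler metric of bounded variation.
\end{itemize}
For $\mathsf{CAT}(0)$ spaces these are theorems of Lytchak and Nagano, and their extension to Busemann spaces was left open by Fujioka and Gu. The proofs use neither angles nor uniqueness of geodesics, and they apply to all proper spaces with a geodesically complete \emph{convex bicombing}.
\end{abstract}

\section{Introduction}

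One of the first questions raised by a class of singular spaces with a curvature bound is whether its members have a natural volume, and whether this volume passes to limits. Under a lower curvature bound the Hausdorff measure serves this purpose, as shown by \textsc{Burago}, \textsc{Gromov} and \textsc{Perelman} in \cite{BGP}. Under an upper bound one has to assume that geodesics are extendable, and even then the dimension may change from one region to another, as it does in a simplicial complex. After earlier work of \textsc{Otsu} and \textsc{Tanoue} \cite{OT} and of \textsc{Kleiner} \cite{Kl}, this case was settled by \textsc{Lytchak} and \textsc{Nagano} in \cite{LN}. They considered the sets and the \emph{canonical measure}
\begin{equation}\label{eq:can}
\X^k:=\Big\{x\in\X:\lim_{r\to0}\dim_{\Ha}B_r(x)=k\Big\},\qquad \mu_\X:=\sum_{k\ge0}\Ha^k\llcorner\X^k .
\end{equation}
They proved that $\mu_\X$ is a Radon measure, that it is continuous under Gromov--Hausdorff convergence, and that it is carried by DC manifolds with a Riemannian metric of bounded variation. (A function is DC if it is locally a difference of convex functions.) \textsc{Cavallucci} and \textsc{Sambusetti} \cite{CS1} then used this measure to characterize the packing condition.\\

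The notion of non-positive curvature due to \textsc{Busemann} \cite{Bu} asks only that the distance between two geodesics be convex. It allows for Finsler behaviour, and it includes strictly convex normed spaces and cube complexes with $\ell^p$ metrics \cite{HHP}. It is not preserved by limits, because geodesics may cease to be unique. What does pass to limits is the following structure, studied by \textsc{Descombes} and \textsc{Lang} in \cite{DL}.

\begin{definition}
A \emph{convex bicombing} on a metric space $(\X,\di)$ is a choice of constant speed geodesics $\sigma_{xy}:[0,1]\to\X$ from $x$ to $y$ such that $\sigma_{yx}(t)=\sigma_{xy}(1-t)$, every affinely reparametrized subarc of a chosen geodesic is a chosen geodesic, and
\[
t\mapsto\di(\sigma_{xy}(t),\sigma_{zw}(t))\quad\text{is convex}\qquad\forall x,y,z,w\in\X .
\]
\end{definition}

The extension of the Lytchak--Nagano theory to separable, locally compact, locally geodesically complete, locally Busemann spaces (\emph{GNPC spaces}) was undertaken by \textsc{Fujioka} and \textsc{Gu}. They treated its topological part in \cite{FG1}. In \cite{FG2} they proved that the local dimension is a finite integer, that $\X^k$ contains a dense open Lipschitz manifold, and that the singular strata are countably rectifiable. The quantitative part, that is, the theory of the canonical measure and the Finsler counterpart of the Riemannian structure, is explicitly left open in \cite[Section 1.1]{FG2}. In particular, it was not known whether $\mu_\X$ is locally finite.\\

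We answer these questions in the class of \emph{locally GCB spaces} (Definition \ref{def:adm}). This class contains the GNPC spaces, as well as the proper spaces with a geodesically complete convex bicombing considered in \cite{CS2}. We show the following.
\begin{itemize}
\item Small balls satisfy $\Ha^k(\X^k\cap B_r(x))\le Cr^k$, where $C$ depends only on the local doubling constant. Moreover $\overline{\X^k}$ is a manifold outside a set of locally finite $\Ha^{k-1}$-measure (Theorem \ref{thm:finite}).
\item Canonical measures converge under Gromov--Hausdorff convergence, provided the curvature condition holds on balls of a fixed size (Theorem \ref{thm:conv}). Precompactness is then equivalent to bounds on dimension and volume (Corollary \ref{cor:pack}).
\item The manifold part has DC charts, in which lengths are given by a Finsler metric of bounded variation (Theorem \ref{thm:finsler}). Averaging this metric gives a canonical Riemannian one (Corollary \ref{cor:BL}).
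\end{itemize}

The estimates of \cite{LN} rest on angles, which are not available here. We replace them by an energy which is monotone in the scale and depends only on the isometry class of a ball. The points where this energy is constant are the vertices of a cone, and in Section \ref{sec:axis} we prove that they form a normed space. For uniquely geodesic cones, related splitting theorems are due to \textsc{Andreev} \cite{An} and to \textsc{Fujioka} and \textsc{Gu} \cite[Theorem 1.7]{FG2}. The version without uniqueness is what makes compactness arguments possible.\\

The measure bounds follow the quantitative stratification scheme of \textsc{Cheeger} and \textsc{Naber} \cite{CN} and of \textsc{Naber} and \textsc{Valtorta} \cite{NV}. As in the work of \textsc{Li} and \textsc{Naber} on Alexandrov spaces \cite{LiN}, distance coordinates take the place of a Reifenberg theorem. The key point is Lemma \ref{lem:pinch}: a short segment joining two almost vertices extends to a long segment close to the set of vertices, however many scales lie in between. Convexity then transfers information from the long segment to the short one. The construction of DC charts adapts an argument of \textsc{Perelman} \cite{Pe} and of \cite{LN}.

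\section{Preliminaries}

Here we fix the class of spaces, describe its limits and introduce the energy. Open and closed balls are denoted by $B_r(x)$ and $\bar B_r(x)$, and $|\cdot|$ is the maximum norm of $\R^k$. With the usual normalization of $\Ha^k$, a ball of radius $r$ in any $k$-dimensional normed space has measure $\omega_kr^k$, where $\omega_k$ is the volume of the Euclidean unit ball (see \cite{Ki}). We pass to subsequences without relabelling.

\subsection{Admissible balls}

Given a convex bicombing, a \emph{segment} is an affine reparametrization of some $\sigma_{xy}$. A \emph{line} is a curve on $\R$ whose restrictions to compact intervals are segments. A function is \emph{convex} if it is convex along segments, and distance functions have this property. We put $\Phi^x_t(y):=\sigma_{xy}(t)$. The map $\Phi^x_t$ is $t$-Lipschitz, and $\Phi^x_s\Phi^x_t=\Phi^x_{st}$.

\begin{definition}[Admissible Ball]\label{def:adm}
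A ball $\bar B_R(o)$ is \emph{admissible} if it is compact and carries a convex bicombing such that
\[
\Phi^x_t(\bar B_r(x))=\bar B_{tr}(x)\qquad\text{whenever }\di(o,x)+r\le R\text{ and }0<t\le1 .
\]
It is \emph{$N$-admissible} if in addition each such $\bar B_r(x)$ is a union of $N$ sets of diameter at most $r/2$. A separable metric space is \emph{locally GCB} if each of its points is the centre of an admissible ball.
\end{definition}

\begin{remark}\label{rmk:adm}
(i) The displayed condition says that segments can be extended inside the ball. It holds for small balls in GNPC spaces (see \cite[Section 2.3]{FG2}). It also holds for all balls in a proper space with a convex bicombing whose segments extend to lines.\\
(ii) The balls $\bar B_r(x)$ in the definition inherit admissibility and $N$-admissibility.\\
(iii) If an admissible ball $\bar B_R(o)$ is a union of $N$ sets of diameter at most $R/4$, then $\bar B_{R/2}(o)$ is $N$-admissible. Indeed $\bar B_r(x)=\Phi^x_{2r/R}(\bar B_{R/2}(x))$ when $\di(o,x)+r\le R/2$.
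\end{remark}

We say that pointed spaces $(\X_j,\di_j,o_j)$ form an \emph{$N$-sequence} if $\bar B_{R_j}(o_j)$ is $N$-admissible for some $R_j\to\infty$. By the theorems of Gromov and Arzel\`a--Ascoli, a subsequence converges in the pointed Gromov--Hausdorff sense, together with its bicombings. The limit is a proper space $\Y$ with a convex bicombing for which all closed balls are $N$-admissible. We call any such space a \emph{model space}. In a model space every segment extends to a line.

Let $\bar B_r(x)$ be admissible and let $y,z\in\bar B_r(x)$. The quotient $\di(\Phi^x_ty,\Phi^x_tz)/t$ is nondecreasing in $t$ and $1$-Lipschitz in $y$ and in $z$, so it converges uniformly as $t\to0$. Hence, as in \cite[Lemma 3.3]{FG2}, the spaces $(\X,\di/t,x)$ converge to a model space $(T_x\X,o)$, the \emph{tangent cone}. We also obtain a $1$-Lipschitz surjection $\log_x:\bar B_r(x)\to\bar B_r(o)$ with $\log_xx=o$ and
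\begin{equation}\label{eq:log}
\di(\log_xy,\log_xz)=\lim_{t\to0}\frac{\di(\Phi^x_ty,\Phi^x_tz)}{t}.
\end{equation}
In particular $\log_x$ preserves the distance from the base point.

\subsection{A monotone energy}

Let $(A_i)_{i\ge1}$ enumerate the symmetric matrices of all sizes with zero diagonal and rational entries in $[0,2]$, and let $m_i$ be the size of $A_i$. For a compact metric space $Z$ of diameter at most $2$ we set
\[
e_i(Z):=\max_{z_1,\dots,z_{m_i}\in Z}\ \min_{a,b}\big(\di(z_a,z_b)-A_i(a,b)\big),\qquad \mathcal E(Z):=\sum_i2^{-i}e_i(Z)\in[-2,0].
\]
The functional $\mathcal E$ is $2$-Lipschitz for the Gromov--Hausdorff distance.

\begin{lemma}\label{lem:energy}
If $\pi:Z\to Z'$ is a $1$-Lipschitz surjection, then $\mathcal E(Z')\le\mathcal E(Z)$, and equality implies that $\pi$ is an isometry.
\end{lemma}

\begin{proof}
A right inverse $s$ of $\pi$ does not decrease distances, so $e_i(Z')\le e_i(Z)$ for all $i$. Suppose that equality holds for all $i$. If $A_i$ is entrywise at most the distance matrix of a finite subset of $Z$, then $e_i(Z')=e_i(Z)=0$. By compactness, every finite subset of $Z$ maps to $Z'$ without decreasing distances. By Tychonoff's theorem there is such a map $g$ defined on all of $Z$. A self-map of a compact metric space which does not decrease distances is a surjective isometry \cite[Section 1.6]{BBI}. This applies to $s\circ g$, and it follows that $g$ and $s$ are bijective isometries.
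\end{proof}

We define the \emph{energy} $E(x,r):=\mathcal E(\bar B_r(x),\di/r)$. It is continuous along convergent $N$-sequences. If $\bar B_r(x)$ is admissible and $s\le r$, Lemma \ref{lem:energy} gives
\[
E(x,s)\le E(x,r),
\]
with equality if and only if $\Phi^x_{s/r}$ multiplies all distances in $\bar B_r(x)$ by $s/r$.

\section{The axis of a cone}\label{sec:axis}

This section describes the points of a model space $\Y$ at which the energy does not depend on the scale.

\begin{definition}
A point $v\in\Y$ is a \emph{vertex} if $E(v,\cdot)$ is constant. The set $V=V(\Y)$ of all vertices is the \emph{axis}, and $\Y$ is a \emph{cone} if $V\ne\emptyset$.
\end{definition}

If $E(v,\cdot)$ is constant on some half line $[a,\infty)$, then each $\Phi^v_t$ multiplies distances by $t$ on all large balls. So it is a bijective homothety of $\Y$, and $v$ is a vertex. In this case we put $\Phi^v_t:=(\Phi^v_{1/t})^{-1}$ for $t>1$. The axis is closed and is defined by the metric alone. It is therefore preserved by all bijective homotheties, \emph{whether or not they preserve the bicombing}. The base point of a tangent cone is a vertex.

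\begin{prop}\label{prop:axis}
Let $\Y$ be a cone and let $o$ be a vertex.
\begin{enumerate}
\item A segment containing two distinct vertices is contained in $V$.
\item $V$ is isometric to a finite-dimensional normed space with origin $o$, and the segments contained in $V$ are its affine segments.
\item There are isometries $\tau_v$ of $\Y$, $v\in V$, such that $\tau_o=\mathrm{id}$, $\tau_v$ acts on $V$ as the translation by $v$, and $\di(\tau_vy,\tau_wy)=\norm{v-w}$ for all $y\in\Y$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\gamma(a),\gamma(b)\in V$ and $a<b$, then $\gamma(t)=\Phi^{\gamma(a)}_{(t-a)/(b-a)}\gamma(b)\in V$ for $t>a$, and symmetrically for $t<b$. This proves 1. It also shows that two distinct vertices lie on a unique line, up to parametrization.

\emph{Flows.} Let $\ell$ be a nonconstant line in $V$ and let $y\in\Y$. For $R>0$ the curve $t\mapsto\Phi^{\ell(-R)}_{1+t/R}(y)$, $t>-R$, consists of segments and passes through $y$ at time $0$. Its distance from $\ell(t)$ is $(1+t/R)\,\di(y,\ell(0))$. Letting $R\to\infty$ we find a line $\ell_y$ with $\ell_y(0)=y$ at constant distance from $\ell$. By convexity, two lines at bounded distance are at constant distance. Hence $\ell_y$ is unique, and the maps $y\mapsto\ell_y(t)$ form a one-parameter group of isometries of $\Y$.

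When $\ell(0)=o$ and $\ell(1)=v$ we denote this group by $\alpha^v_t$, and we put $\alpha^o_t:=\mathrm{id}$. Every line $\ell$ in $V$ is an orbit of some $\alpha^v$, because the line $\ell_o$ lies in $V$ and defines the same flow. We claim that
\begin{equation}\label{eq:flows}
\di(\alpha^v_ty,\alpha^w_ty)\le|t|\,\di(v,w)\qquad\forall y\in\Y,\ t\in\R .
\end{equation}
For $t\ge0$ the left-hand side is convex in $t$, vanishes at $0$, and is at most $t\,\di(v,w)+2\di(y,o)$. This gives the claim for $t\ge0$. For $t<0$ the left-hand side equals $\di(\alpha^w_{-t}y',\alpha^v_{-t}y')$ with $y'=\alpha^v_ty$.

\emph{Affine functions.} We argue as in Mazur's theorem on generic differentiability. Let $f:=\di(o,\cdot)$ and, for $x,v\in V$,
\[
\kappa(x,v):=\inf_{t>0}\frac{f(\alpha^v_tx)+f(\alpha^v_{-t}x)-2f(x)}{t}\ge0 .
\]
For fixed $v$ this is upper semicontinuous in $x$, and it vanishes at all but countably many points of each orbit. So it vanishes on a dense $G_\delta$ subset of $V$. By \eqref{eq:flows} it is Lipschitz in $v$. Baire's theorem then gives a dense set $D\subset V$ such that, for all $x\in D$ and $v\in V$, the function $t\mapsto f(\alpha^v_tx)$ has a derivative $\beta_x(v)$ at $0$. For $x\in D$ define
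\[
b_x(u):=\lim_{t\to0}\frac{f(\Phi^x_tu)-f(x)}t=\lim_{t\to0}\Big(\di(u,\Phi^x_{1/t}o)-\frac{f(x)}t\Big).
\]
The second expression shows that $b_x$ is convex and $1$-Lipschitz. The first shows that $b_x(\alpha^v_sx)=s\beta_x(v)$. A convex function on $\R$ at bounded distance from an affine one is affine with the same slope. Thus $b_x$ is affine with slope $\beta_x(v)$ along every orbit of $\alpha^v$.

We have $\beta_x(x)=\di(o,x)$, and $|\beta_x(v)-\beta_x(x)|\le\di(v,x)$ by \eqref{eq:flows}. Hence $\sup_{x\in D}\beta_x(v)=\di(o,v)$, which is the speed of the orbits of $\alpha^v$. It follows that $u\mapsto(b_x(u)-b_x(o))_{x\in D}$ is an isometric embedding of $V$ into $\ell^\infty(D)$ which maps lines onto affine lines. Its image is a locally compact linear subspace. This proves 2.

Finally put $\tau_v:=\alpha^v_1$. On $V$ this is the translation by $v$. The isometry $\tau:=\tau_w^{-1}\tau_v$ acts on $V$ as the translation by $v-w$, so
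\[
n\,\di(\tau y,y)\ge\di(\tau^ny,y)\ge n\norm{v-w}-2\di(y,o)\qquad\forall n\ge1 .
\]
Together with \eqref{eq:flows}, this proves 3.
\end{proof}

\noindent We write $\ax(\Y):=\dim V(\Y)$. A comparison of volumes gives $\ax(\Y)\le\log_2N$. By item 3, all vertices have the same energy.

\begin{lemma}\label{lem:offaxis}
If $\Y$ is a cone and $y\in\Y\setminus V$, then $\ax(T_y\Y)>\ax(\Y)$.
\end{lemma}

\begin{proof}
Consider the points $\tau_{rv}y$, $v\in V$, and $\Phi^o_{1+r}y$ in the spaces $(\Y,\di/r,y)$, as $r\to0$. They are images of $y$ under homotheties whose ratio tends to $1$. Their energy at any fixed rescaled radius therefore tends to $\lim_{s\to0}E(y,s)$, and they subconverge to vertices of $T_y\Y$. The points $\tau_{rv}y$ yield an isometric embedding $V\to V(T_y\Y)$. This embedding is not onto, because
\[
\di(\Phi^o_{1+r}y,\tau_{rv}y)\ge\di(\Phi^o_{1+r}y,V)-\di(\tau_{rv}y,V)=r\,\di(y,V).
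\]
We conclude by invariance of domain.
\end{proof}

\begin{definition}
Fix $N$. A ball $B_r(x)$ is \emph{$(k,\eps)$-symmetric} if $(\bar B_r(x),\di/r,x)$ has pointed Gromov--Hausdorff distance less than $\eps$ from the closed unit ball around a vertex of a cone $\Y$ with $\ax(\Y)\ge k$. In a locally GCB space we put
\[
\Sing^k:=\{x:\ax(T_x\X)\le k\},\qquad\Reg_k:=\{x:T_x\X\text{ is a $k$-dimensional normed space}\}.
\]
\end{definition}

\begin{remark}\label{rmk:slow}
Suppose that the balls $\bar B_{r_j}(x_j)\subset\X_j$ are $N$-admissible and $(k,\eps_j)$-symmetric, with $\eps_j\to0$. Put $s_j:=\sqrt{\eps_j}\,r_j$. Then $(\X_j,\di_j/s_j,x_j)$ is an $N$-sequence with the same limits as the comparison cones. Limits of vertices are vertices, and a limit of $k$-dimensional normed spaces is again such a space. So every limit is a cone with $\ax\ge k$, pointed at a vertex. In particular, for each $x\in\Sing^k$ there is $\eps>0$ such that no ball $B_r(x)$ with $r\le\eps$ is $(k+1,\eps)$-symmetric.
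\end{remark}

\section{Almost Affine Maps}

We now construct coordinates along the axis. Throughout the section, $(\X_j,\di_j,o_j)$ is an $N$-sequence converging to a cone $(\Y,o)$, where $o$ is a vertex, and $n:=\ax(\Y)$. The differentials of the norm of $V$ at its differentiability points span $V^*$. We choose $n$ such points $u_i$ with independent differentials, and we use these differentials as coordinates to identify $V$ with $(\R^n,\norm\cdot)$.

\begin{lemma}\label{lem:affine}
For every $\delta>0$ there are functions $f^\pm_{i,j}$ on $\X_j$, $1\le i\le n$, each of the form $\di_j(p,\cdot)-\di_j(p,o_j)$, with the following property. Let $\gamma_j:[-4,4]\to\X_j$ be unit speed segments converging to a segment $t\mapsto a+tv$ in $V$, with $\norm a\le1$. Then, for large $j$, all difference quotients of $f^\pm_{i,j}\circ\gamma_j$ on $[-3,3]$ differ from $\pm v_i$ by at most $\delta$.
\end{lemma}

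\begin{proof}
For $L$ large, the function $a\mapsto\norm{a\pm Lu_i}-L\norm{u_i}$ is within $\delta/3$ of $\pm a_i$ on $\{\norm a\le5\}$. Define $f^\pm_{i,j}$ using points of $\X_j$ which converge to $\mp Lu_i$. For large $j$, the convex function $f^\pm_{i,j}\circ\gamma_j$ is within $\delta/2$ of an affine function of slope $\pm v_i$ on $[-4,4]$. Its difference quotients on $[-3,3]$ lie between those over $[-4,-3]$ and $[3,4]$.
\end{proof}

\noindent We put $F_j:=(f^+_{1,j},\dots,f^+_{n,j})$. This map is $1$-Lipschitz for the maximum norm, whatever the value of $\delta$. When the limit is a normed space, it is a chart of the following kind.

\begin{definition}[Convex Chart]
Let $U$ be an open subset of $B_R(x)$, where $\bar B_R(x)$ is admissible. A \emph{convex chart} on $U$ consists of convex Lipschitz functions $f_1,\dots,f_k,g$ on $\bar B_R(x)$ such that $F=(f_1,\dots,f_k)$ is a bi-Lipschitz map from $U$ onto an open subset of $\R^k$, and $G:=g\circ F^{-1}$ satisfies $\partial_iG\le-1/2$ almost everywhere for all $i$. We denote by $M^k$ the union of the domains of all $k$-dimensional convex charts.
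\end{definition}

\begin{prop}\label{prop:chart}
Suppose that $\Y=V$, and let $\zeta>0$. If $\delta$ is small enough, then for all large $j$ the map $F_j$ is $(1+\zeta)$-bi-Lipschitz from $B_1(o_j)$ onto an open subset of $V$ containing $B_{1-\zeta}(0)$. Moreover $B_1(o_j)\subset M^n$.
\end{prop}

\begin{proof}
All segments of $\Y$ are affine. By compactness and Lemma \ref{lem:affine}, two facts hold for large $j$. First, every unit speed segment $\gamma:[-4,4]\to\X_j$ with $\gamma(0)\in B_1(o_j)$ satisfies the conclusion of the lemma for some unit vector $v$. Second, for every $x\in B_1(o_j)$ and every unit vector $v$, some such segment with $\gamma(0)=x$ satisfies it with $2\delta$ in place of $\delta$. In both cases
\[
\norm{F_j(\gamma(t))-F_j(\gamma(0))-tv}\le\delta't\qquad\forall t\in[0,3],
\]
where $\delta'=C(V)\delta$. Since segments extend, the first fact gives the bi-Lipschitz bound.

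Let $x\in B_1(o_j)$ and $w\in V$ satisfy $\di_j(o_j,x)+\norm w/(1-\delta')<1$. The second fact gives $x'$ with $\di_j(x,x')=\norm w$ and $\norm{F_j(x')-F_j(x)-w}\le\delta'\norm w$. Iterating, we find a point of $B_1(o_j)$ which is mapped to $F_j(x)+w$. So the image is open and contains $B_{1-\delta'}(0)$.

Finally let $g:=\sum_if^-_{i,j}$. By the first fact, $g+\sum_if^+_{i,j}$ is $2n\delta$-Lipschitz on $B_1(o_j)$. Hence $\partial_i(g\circ F_j^{-1})\le-1/2$ when $\delta$ is small.
\end{proof}

The next result says that a regular point of dimension $k$ cannot be close to a $k$-dimensional axis, unless that axis is the whole cone.

\begin{prop}\label{prop:gap}
Suppose that $o_j\in\Reg_k(\X_j)$ for all $j$ and that $n\ge k$. Then $\Y=V$ and $n=k$.
\end{prop}

\begin{proof}
The spaces $T_{o_j}\X_j$ subconverge to a $k$-dimensional normed space $W$. The maps $\log_{o_j}$ subconverge to a $1$-Lipschitz map $\lambda:\Y\to W$ with $\norm{\lambda(y)}_W=\di(o,y)$.

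Let $v,w\in V\setminus\{o\}$, $y_j\to v$ and $z_j\to w$. Extend the segments from $o_j$ to $y_j$ and to $z_j$ in both directions. By Proposition \ref{prop:axis}, the extensions converge to affine segments of $V$. We apply Lemma \ref{lem:affine} to both of them, and use \eqref{eq:log} and the fact that $F_j$ is $1$-Lipschitz. This gives
\[
\norm{\lambda(v)-\lambda(w)}_W\ge|v-w|-\delta(\norm v+\norm w).
\]
As $\delta$ is arbitrary, $\lambda|_V$ is injective. It is also continuous and proper. By invariance of domain, $n=k$ and $\lambda|_V$ is a homeomorphism onto $W$.

Suppose that there is $y\in\Y\setminus V$. Then $W\ne\{0\}$, so $k\ge1$. The inclusion of $V\setminus\{o\}$ into $\Y\setminus\{o\}$ is null-homotopic: first use $(v,t)\mapsto\tau_v\Phi^o_ty$ with $t$ going from $0$ to $1$, and then $(v,s)\mapsto\tau_{sv}y$ with $s$ going from $1$ to $0$. Neither homotopy meets $o$, because $\tau_v$ and $\Phi^o_t$, $t>0$, preserve $\Y\setminus V$. Composing with $\lambda$, we see that $W\setminus\{0\}$ is contractible, which is false.
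\end{proof}

\section{Estimates on the Singular Strata}

The purpose of this section is a sharp covering bound for the points which have no $(k+1,\eps)$-symmetric ball. We fix $N$, $k$ and $\eps$, and all constants may depend on them. The first lemma deals with points whose energy is almost constant.

\begin{lemma}\label{lem:pinch}
There is $\eta\in(0,1/2)$ with the following property. Suppose that $\bar B_{2/\eta}(o)$ is $N$-admissible, that $B_1(o)$ is not $(k+1,\eps)$-symmetric, and that $E(o,1/\eta)-E(o,1)\le\eta$. Then there is a $1/\eta$-Lipschitz map $F:\X\to\R^k$ such that $|F(x)-F(y)|\ge\di(x,y)$ for all distinct $x,y\in B_1(o)$ satisfying
\begin{equation}\label{eq:pinch}
E(z,1/\eta)-E(z,\di(x,y))\le\eta\qquad\text{for }z=x\text{ and for }z=y .
\end{equation}
\end{lemma}

\begin{proof}
Take counterexamples $(\X_j,o_j)$ with $\eta_j\to0$. They subconverge to a cone $(\Y,o)$, where $o$ is a vertex and $\ax(\Y)\le k$. Choose $c>0$ with $|v|\ge c\norm v$ on $V$, and let $F_j$ be given by Lemma \ref{lem:affine} with $\delta=c/2$. For large $j$ the map $2F_j/c$, completed by zero coordinates, is $1/\eta_j$-Lipschitz. So there are distinct $x_j,y_j\in B_1(o_j)$ which satisfy \eqref{eq:pinch} and
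\begin{equation}\label{eq:bad}
|F_j(x_j)-F_j(y_j)|<\tfrac c2\,t_j,\qquad t_j:=\di_j(x_j,y_j).
\end{equation}
Extend the segment between them to a unit speed segment $\gamma_j:[-4,4]\to\X_j$ with $\gamma_j(0)=x_j$ and $\gamma_j(t_j)=y_j$. Let $\gamma$ be a limit of the $\gamma_j$. By \eqref{eq:pinch}, $\gamma(0)$ is a vertex. It suffices to find a second vertex on $\gamma$. Then $\gamma$ lies in $V$ by Proposition \ref{prop:axis}, and Lemma \ref{lem:affine} contradicts \eqref{eq:bad}.

If $t_j\to t>0$, then $\gamma(t)=\lim y_j$ is a vertex by \eqref{eq:pinch}. Suppose that $t_j\to0$. Let $(\Y',x')$ be a limit of $(\X_j,\di_j/t_j,x_j)$, and let $y'\in\Y'$ be the limit of the $y_j$. By \eqref{eq:pinch}, $E(y',\cdot)$ is constant on $[1,\infty)$, so $y'$ is a vertex of $\Y'$.

The maps $\Phi^{x_j}_{t_j}$ are $1$-Lipschitz from $\di_j$ to $\di_j/t_j$. They subconverge to a $1$-Lipschitz map $\Psi:\Y\to\Y'$ which sends $\bar B_R(\gamma(0))$ onto $\bar B_R(x')$ for every $R$. For $R\ge1$ and large $j$ we have $E(x_j,R)-E(x_j,t_jR)\le\eta_j$, so these two balls have the same energy. By Lemma \ref{lem:energy}, $\Psi$ is an isometry. Since $\Phi^{x_j}_{t_j}(\gamma_j(1))=y_j$, we have $\Psi(\gamma(1))=y'$. Being a vertex is a metric property, so $\gamma(1)$ is a vertex of $\Y$.
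\end{proof}

Near a point where the energy has dropped, the points where it has not dropped form a lower-dimensional set.

\begin{lemma}\label{lem:drop}
For all $\eta,\theta\in(0,1/2)$ there is $0<\beta<\min\{\eta,\theta\}$ with the following property. Suppose that $\bar B_{4/\beta}(x)$ is $N$-admissible, that no ball $B_s(x)$ with $\beta\le s\le1$ is $(k+1,\eps)$-symmetric, and that $E(x,1/2)\le e-\eta$ for some $e\in\R$. Then
\[
P:=\{y\in B_1(x):e-\beta\le E(y,\beta)\le E(y,1/\beta)\le e\}
\]
is a union of at most $17^k\theta^{1-k}$ sets of diameter less than $\theta$.
\end{lemma}

\begin{proof}
Take counterexamples with $\beta_j\to0$. The sets $P_j$ are nonempty, so we may assume that $e_j\to e$ and that $(\X_j,x_j)\to(\Y,x)$. Limits of points of $P_j$ are vertices of energy $e$. Hence $\Y$ is a cone, and $x$ is not a vertex because $E(x,1/2)\le e-\eta$.

If $\ax(\Y)\ge k$, Lemma \ref{lem:offaxis} gives $s\in(0,1]$ such that $B_s(x)$ is $(k+1,\eps/2)$-symmetric. Then $B_s(x_j)$ is $(k+1,\eps)$-symmetric for large $j$, against the hypothesis. So $\ax(\Y)\le k-1$, which is already absurd if $k=0$. The sets $P_j$ subconverge to a subset of $V$ of diameter at most $2$. This subset is covered by $(1+16/\theta)^{k-1}\le17^k\theta^{1-k}$ balls of radius $\theta/4$, a contradiction for large $j$.
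\end{proof}

\begin{theorem}\label{thm:cover}
There is $C=C(N,k,\eps)$ such that, if $\bar B_{2r}(o)$ is $N$-admissible and $0<\rho\le r$, the set
\[
\{x\in B_r(o):\text{no ball }B_s(x)\text{ with }\rho\le s\le r\text{ is $(k+1,\eps)$-symmetric}\}
\]
is a union of at most $C(r/\rho)^k$ sets of diameter less than $\rho$.
\end{theorem}

\begin{proof}
We rescale so that $\rho=1$. Take $\eta$ from Lemma \ref{lem:pinch} and put $C_1:=(3/\eta)^k$. Choose $\theta\in(0,1/2)$ with $17^kC_1\theta\le1/2$, and then take $\beta$ from Lemma \ref{lem:drop}.

For $r\ge1$, an \emph{$(e,r)$-set} is a set $S$ of diameter less than $r$, in any space, such that every $x\in S$ has the following properties: $\bar B_{4r/\beta}(x)$ is $N$-admissible, $E(x,r/\beta)\le e$, and no ball $B_s(x)$ with $1\le s\le r$ is $(k+1,\eps)$-symmetric. Let $n(S)$ be the least number of sets of diameter less than $1$ which cover $S$. Fix $M\ge1$, and let $Q(e)$ be the supremum of $n(S)/r^k$ over all $(e,r)$-sets with $r\le M$. By doubling $Q(e)<\infty$, and $Q(e)=0$ for $e<-2$. We claim that
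\begin{equation}\label{eq:rec}
Q(e)\le C+C\,Q(e-\beta)+\tfrac12Q(e),
\end{equation}
with $C$ independent of $M$.

Let $S$ be an $(e,r)$-set. For $x\in S$, let $r_x$ be the smallest number $s\ge1$ of the form $2^{-m}r$, $m\ge0$, such that $E(x,s)\ge e-\eta$. If there is none, put $r_x:=r$. In both cases
\begin{equation}\label{eq:rx}
r_x<2\qquad\text{or}\qquad E(x,r_x/2)<e-\eta .
\end{equation}
Choose points $x_1,x_2,\ldots\in S$ successively, each one maximizing $r_x$ among the points not covered by the previous balls $B_{r_i}(x_i)$, where $r_i:=r_{x_i}$. We obtain a finite cover of $S$ with $\di(x_i,x_l)\ge\max\{r_i,r_l\}$ for $i\ne l$.

If $r_1=r$, there is only one ball. Otherwise $e-\eta\le E(x_i,r_i)\le E(x_i,r/\eta)\le e$ for all $i$, and we apply Lemma \ref{lem:pinch} at $x_1$, at scale $r$. The open cubes of side $r_i$ centred at the points $F(x_i)$ are disjoint and lie in a cube of side $3r/\eta$. (If $k=0$, the lemma shows that there is only one centre.) In every case
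\begin{equation}\label{eq:pack}
\sum_ir_i^k\le C_1r^k .
\end{equation}

Put $S_i:=S\cap B_{r_i}(x_i)$. If $r_i<\beta^{-2}$, then $n(S_i)\le C\le Cr_i^k$ by doubling. Otherwise \eqref{eq:rx} allows us to apply Lemma \ref{lem:drop} at $x_i$, at scale $r_i$. It splits the points $y\in S_i$ with $E(y,\beta r_i)\ge e-\beta$ into at most $17^k\theta^{1-k}$ sets, each of which is an $(e,\theta r_i)$-set. By doubling, the remaining points of $S_i$ split into at most $C$ sets of diameter less than $\beta^2r_i$, each of which is an $(e-\beta,\beta^2r_i)$-set. Therefore
\[
n(S_i)\le\big(C+C\,Q(e-\beta)+17^k\theta\,Q(e)\big)\,r_i^k .
\]
Summing over $i$ and using \eqref{eq:pack}, we obtain \eqref{eq:rec}.

Iterating \eqref{eq:rec} at most $2/\beta+1$ times bounds $Q(0)$ independently of $M$. If $r\ge4/\beta$, the set in the statement is a union of boundedly many $(0,\beta r/4)$-sets, and we are done. If $r<4/\beta$, doubling suffices.
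\end{proof}

\noindent Letting $\rho\to0$ and recalling Remark \ref{rmk:slow}, we obtain the following consequence.

\begin{corollary}\label{cor:strata}
If $\bar B_{2r}(o)$ is $N$-admissible, the set of points $x\in B_r(o)$ such that no ball $B_s(x)$ with $s\le r$ is $(k+1,\eps)$-symmetric has $\Ha^k$-measure at most $Cr^k$. In every locally GCB space, $\Ha^k$ is $\sigma$-finite on $\Sing^k$.
\end{corollary}

\section{Main Results}

We can now study the canonical measure \eqref{eq:can} of a locally GCB space $\X$. We first identify the set which carries it. For GNPC spaces, statements of this kind were proved in \cite{FG2}. We use the convention $\Sing^{-1}=\emptyset$.

\begin{prop}\label{prop:dim}
The sets $\X^k$, for integers $k\ge0$, form a partition of $\X$. Moreover $\Reg_k\subset M^k\subset\X^k$, the set $\Reg_k$ is dense in $\X^k$, and $\X^k\setminus\Reg_k\subset\Sing^{k-1}$. In particular $\Ha^k(\X^k\setminus\Reg_k)=0$.
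\end{prop}

\begin{proof}
Proposition \ref{prop:chart} gives $\Reg_k\subset M^k$, and clearly $M^k\subset\X^k$. Let $U$ be a nonempty open set whose points are centres of $N$-admissible balls, and let $n$ be the maximum of $\ax(T_x\X)$ on $U$. By Corollary \ref{cor:strata}, $\dim_\Ha U\le n$.

Take any $x\in U$ with $\ax(T_x\X)=n$. Starting from $T_x\X$, pass repeatedly to the tangent cone at a point off the axis. By Lemma \ref{lem:offaxis} this process ends at a normed space $W$ with $\dim W\ge n$, and the inequality is strict unless $x\in\Reg_n$. By a diagonal argument, $W$ is the limit of an $N$-sequence $(\X,\di/s_j,x_j)$ with $s_j\to0$ and $x_j\to x$. Proposition \ref{prop:chart} then gives $\dim_\Ha U\ge\dim W$. Hence $\dim_\Ha U=n$ and $x\in\Reg_n$.

Applying this to small neighbourhoods of a point proves the first assertions. The last one follows from Corollary \ref{cor:strata}.
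\end{proof}

\subsection{Finiteness of the canonical measure}

\begin{theorem}\label{thm:finite}
The canonical measure of a locally GCB space is a Radon measure with full support. More precisely, if $\bar B_{2r}(o)$ is $N$-admissible, then $\X^k\cap B_{2r}(o)=\emptyset$ for $k>\log_2N$, and
\[
\Ha^k\big(\X^k\cap B_r(o)\big)\le C(N)r^k\quad(k\ge0),\qquad
\Ha^{k-1}\big((\overline{\X^k}\setminus M^k)\cap B_r(o)\big)\le C(N)r^{k-1}\quad(k\ge1).
\]
If $\bar B_r(o)$ is admissible and $\dim_\Ha B_r(o)\le n$, then
\begin{equation}\label{eq:lower}
\mu_\X(B_r(o))\ge\min_{0\le k\le n}\omega_k\Big(\frac r{n+2}\Big)^k .
\end{equation}
\end{theorem}

\begin{proof}
The bound on $k$ follows from Proposition \ref{prop:dim}, since $\ax\le\log_2N$. We claim that, for some $\eps=\eps(N)$, no $N$-admissible ball centred in $\Reg_k$ is $(k+1,\eps)$-symmetric, and none centred in $\overline{\X^k}\setminus M^k$ is $(k,\eps)$-symmetric.

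Otherwise Remark \ref{rmk:slow} provides an $N$-sequence, based at such centres, which converges to a cone with $\ax\ge k+1$ in the first case and $\ax\ge k$ in the second. Since $\Reg_k$ is dense in $\X^k$, we may move the base points into $\Reg_k$ without changing the limit. By Proposition \ref{prop:gap}, the limit is a $k$-dimensional normed space. This is absurd in the first case. In the second case, Proposition \ref{prop:chart} shows that the original centres lie in $M^k$, which is again absurd. The two upper bounds now follow from Corollary \ref{cor:strata} and Proposition \ref{prop:dim}.

To prove \eqref{eq:lower}, put $s:=r/(n+2)$. The dimensions of the balls $B_{ms}(o)$, $1\le m\le n+2$, are nondecreasing integers between $0$ and $n$. So $B_{ms}(o)$ and $B_{(m+1)s}(o)$ have the same dimension $k$ for some $m\le n+1$. Take $y\in\Reg_k\cap B_{ms}(o)$. The map $\log_y$ is $1$-Lipschitz from $\bar B_s(y)$ onto a ball of radius $s$ in a $k$-dimensional normed space. Thus $\Ha^k(\bar B_s(y))\ge\omega_ks^k$. No point of $\bar B_s(y)$ has local dimension greater than $k$, and those of smaller local dimension form an $\Ha^k$-null set. This proves \eqref{eq:lower}.
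\end{proof}

\subsection{Convergence of the canonical measures}

The assumption on the size of admissible balls in the next theorem plays the role of the bound on the injectivity radius in \cite{LN}. It is automatic for proper spaces with a geodesically complete convex bicombing.

\begin{theorem}\label{thm:conv}
Let $\X_j$ be proper length spaces in which all closed balls of a fixed radius $R$ are admissible. Suppose that $(\X_j,o_j)$ converges to a proper space $(\X,o)$ in the pointed Gromov--Hausdorff sense. Then all closed balls of radius $R$ in $\X$ are admissible, and $\Ha^k\llcorner\X_j^k$ converges weakly to $\Ha^k\llcorner\X^k$ for every $k$. In particular $\mu_{\X_j}$ converges weakly to $\mu_\X$.
\end{theorem}

\begin{proof}
Closed balls of length spaces converge to closed balls, and their bicombings subconverge. So admissibility passes to the limit. By Remark \ref{rmk:adm}, on each bounded region the balls of radius $R/2$ are $N$-admissible, with $N$ independent of $j$. By Theorem \ref{thm:finite}, only finitely many $k$ occur there, and the measures $\Ha^k\llcorner\X^k_j$ subconverge. Any limit $\nu$ satisfies $\nu(B_r(x))\le Cr^k$ locally. Hence $\nu\le C\Ha^k$ locally, and $\nu(\Sing^{k-1})=0$ by Corollary \ref{cor:strata}.

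Let $x$ be in the support of $\nu$. There are points $x_j\in\Reg_k(\X_j)$ converging to $x$. If $s_j\to0$ slowly enough, then $(\X_j,\di_j/s_j,x_j)\to T_x\X$. By Proposition \ref{prop:gap}, either $x\in\Sing^{k-1}$ or $x\in\Reg_k$. Thus $\nu$ is concentrated on $\Reg_k$.

Now let $x\in\Reg_k$ and $x_j\to x$. We claim that
\begin{equation}\label{eq:density}
\lim_{r\to0}\ \limsup_{j\to\infty}\ \bigg|\frac{\Ha^k(\X_j^k\cap B_r(x_j))}{\omega_kr^k}-1\bigg|=0 .
\end{equation}
If not, we can choose radii $r_m\to0$ and indices $j_m$ along which the quotient stays away from $1$, and such that $(\X_{j_m},\di_{j_m}/r_m,x_{j_m})\to T_x\X$. By Proposition \ref{prop:chart}, the unit balls of these rescaled spaces lie in $M^k$ and their measures tend to $\omega_k$. This is a contradiction.

By \eqref{eq:density}, $\nu(B_r(x))/(\omega_kr^k)\to1$ as $r\to0$. The same holds for $\Ha^k(B_r(x))$, as we see by taking the constant sequence $\X_j=\X$. The measure $\Ha^k$ is locally doubling on the Lipschitz manifold $M^k$, so the Lebesgue differentiation theorem holds there. The density of $\nu$ with respect to $\Ha^k$ is therefore $1$ almost everywhere on $\Reg_k$. By Proposition \ref{prop:dim}, $\nu=\Ha^k\llcorner\X^k$.
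\end{proof}

\noindent As a consequence of Theorem \ref{thm:finite}, we also obtain the analogue of the compactness criteria in \cite{LN,CS1}.

\begin{corollary}\label{cor:pack}
Let $\mathcal F$ be a family of proper length spaces in which all closed balls of radius $R$ are admissible. The pointed spaces $(\X,x)$, with $\X\in\mathcal F$ and $x\in\X$, form a Gromov--Hausdorff precompact family if and only if $\dim_\Ha\X$ and $\mu_\X(B_R(x))$ are uniformly bounded.
\end{corollary}

\begin{proof}
Under precompactness, all balls of radius $R/2$ are $N$-admissible for a single $N$, and the upper bounds of Theorem \ref{thm:finite} apply. Conversely, for each $s\le R/4$, the bound \eqref{eq:lower} limits the number of disjoint balls of radius $s$ centred in $B_{R/2}(x)$. In length spaces this makes the balls of any fixed radius uniformly totally bounded, and Gromov's theorem applies.
\end{proof}

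\subsection{The Finsler structure}

It remains to describe the distance on $M^k$. In a convex chart $(F,g)$ we write $D(a,b):=\di(F^{-1}a,F^{-1}b)$ and $G=g\circ F^{-1}$.

\begin{theorem}\label{thm:finsler}
In every convex chart the following statements hold.
\begin{enumerate}
\item The function $D$ is DC near the diagonal, and $h\circ F^{-1}$ is DC for every convex Lipschitz function $h$. In particular, transition maps between convex charts of the same bicombing are DC.
\item The limit $\Fin(a,v):=\lim_{t\downarrow0}D(a,a+tv)/t$ exists for all $a$ and $v$, and every Lipschitz curve $c$ has length $\int\Fin(c,\dot c)\de t$.
\item There is a set of $\sigma$-finite $\Ha^{k-1}$-measure such that, for every $a$ outside it, $\Fin(a,\cdot)$ is a norm and $\Fin$ is continuous at $(a,v)$ for all $v$.
\item The functions $\Fin(\cdot,v)$ have locally bounded variation, uniformly for $|v|\le1$.
\end{enumerate}
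\end{theorem}

\begin{proof}
1. We work in a small cube. For $L$ large, $H:=(h+Lg)\circ F^{-1}$ is nonincreasing in each coordinate. Let $m$ be the midpoint of the segment between $F^{-1}a$ and $F^{-1}b$. Since the $f_i$ are convex, $F(m)\le(a+b)/2$ in each coordinate. Hence
\[
H\Big(\frac{a+b}2\Big)\le H(F(m))\le\frac{H(a)+H(b)}2 ,
\]
so $H$ is convex. Taking $h=0$ shows that $G$ is convex. The same argument, applied to pairs of points, shows that
\begin{equation}\label{eq:convex}
(a,b)\mapsto D(a,b)+LG(a)+LG(b)\quad\text{is convex.}
\end{equation}

2. DC functions have directional derivatives, so $\Fin$ exists. It is positively homogeneous and Lipschitz in $v$. The metric speed of $c$ equals $\Fin(c,\dot c)$ wherever $c$ is differentiable and this speed exists, hence almost everywhere.

3. A convex function on an open subset of $\R^k$ is differentiable outside a set of $\sigma$-finite $\Ha^{k-1}$-measure \cite{AK}. Let $G$ be differentiable at $a_0=F(x_0)$, and put $\beta_i:=-\partial_iG(a_0)\ge1/2$. The subdifferential of $G$ is continuous at $a_0$. So, given $\delta>0$, the function $g+\sum_i\beta_if_i$ is $\delta$-Lipschitz on $B_{3s}(x_0)$ for all small $s$. All its summands are convex. Hence the slope of each $f_i$ varies by at most $4\delta$ along any unit speed segment in this ball.

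Let $x_j\ne y_j$ tend to $x_0$, with $(F(y_j)-F(x_j))/\di(x_j,y_j)\to w$. Extend the segment from $x_j$ to $y_j$ to length $s$ and pass to the limit. We find a point $z$ with $\di(x_0,z)=s$ and $|F(z)-a_0-sw|\le4\delta s$. Thus $|D(a_0,a_0+sw)-s|\le C\delta s$. Letting $s\to0$ and then $\delta\to0$ gives $\Fin(a_0,w)=1$. We have shown that
\[
D(a,b)=\Fin(a_0,b-a)+o(|b-a|)\qquad\text{as }a,b\to a_0 ,
\]
and both assertions follow.

4. Fix $|v|\le1$ and a small cube $Q$, and put $\Fin_t(a):=D(a,a+tv)/t$. Let $|u|\le t$. The pair $(a+u,a+u+tv)$ is the midpoint of $(a,a+2tv)$ and $(a+2u,a+2u)$. So \eqref{eq:convex} gives
\[
\Fin_t(a+u)\le\Fin_{2t}(a)+\frac L{2t}\big(\Delta_uG(a+u)+\Delta_{u-tv}G(a+u+tv)\big),
\]
where $\Delta_wG(b):=G(b+w)+G(b-w)-2G(b)\ge0$. The integral of $\Delta_wG$ over a cube is the difference of the integrals of $G(\cdot+w)-G$ over that cube and over its translate by $-w$. Since $G$ is Lipschitz, it is at most $C|w|^2$. Hence
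\[
\int_Q\big(\Fin_t(a+u)-\Fin_{2t}(a)\big)^+\de a\le Ct .
\]
By the triangle inequality, $\Fin_{2t}(a)\le\frac12(\Fin_t(a)+\Fin_t(a+tv))$. As the functions $\Fin_t$ are uniformly bounded, this gives $\int_Q(\Fin_{2t}(a)-\Fin_t(a+u))\de a\le Ct$. The two estimates together yield
\[
\norm{\Fin_t(\cdot+u)-\Fin_{2t}}_{L^1(Q)}\le Ct\qquad\forall\,|u|\le t .
\]
Taking $u=0$ and summing over dyadic scales, we get $\norm{\Fin_t-\Fin(\cdot,v)}_{L^1(Q)}\le Ct$. Now take $t=|u|$. On a slightly smaller cube $Q'$ we obtain
\begin{equation}\label{eq:BV}
\norm{\Fin(\cdot+u,v)-\Fin(\cdot,v)}_{L^1(Q')}\le C|u|
\end{equation}
for small $u$, with $C$ independent of $v$. This is the required bound.
\end{proof}

A Finsler metric determines a Riemannian one by averaging over its unit balls. This is the Binet--Legendre construction of \textsc{Centore} \cite{Ce} and of \textsc{Matveev} and \textsc{Troyanov} \cite{MT}.

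\begin{corollary}\label{cor:BL}
Put $K_a:=\{v:\Fin(a,v)\le1\}$. The quadratic forms
\[
\xi\mapsto\frac{k+2}{\mathrm{vol}(K_a)}\int_{K_a}\langle\xi,v\rangle^2\de v
\]
on covectors define, almost everywhere on $M^k$, a Riemannian metric of locally bounded variation. It is independent of the chart and invariant under isometries.
\end{corollary}

\begin{proof}
In polar coordinates, the coefficients are Lipschitz functions of $\Fin(a,\cdot)\in L^1(S^{k-1})$, because $\Fin$ is bounded above and below on the sphere. So \eqref{eq:BV} gives bounded variation. Changes of chart and isometries are locally bi-Lipschitz in coordinates, and their differentials preserve $\Fin$ almost everywhere. Hence they preserve the averaged forms.
\end{proof}

\begin{remark}
In the setting of \cite{LN} the Riemannian metric is continuous outside a set of codimension two, whereas item 3 of Theorem \ref{thm:finsler} gives only codimension one. This cannot be improved for general convex charts: already in a normed plane with corners, distance functions fail to be differentiable along rays.
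\end{remark}

\begin{thebibliography}{99}
\bibitem{AK} R.~D. Anderson and V.~L. Klee, \emph{Convex functions and upper semi-continuous collections}, Duke Math. J. 19 (1952).
\bibitem{An} P.~D. Andreev, \emph{Normed space structure on a Busemann G-space of cone type}, Math. Notes 101 (2017).
\bibitem{BBI} D. Burago, Yu. Burago and S. Ivanov, \emph{A course in metric geometry}, American Mathematical Society, 2001.
\bibitem{BGP} Yu. Burago, M. Gromov and G. Perelman, \emph{A.~D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).
\bibitem{Bu} H. Busemann, \emph{Spaces with non-positive curvature}, Acta Math. 80 (1948).
\bibitem{CS1} N. Cavallucci and A. Sambusetti, \emph{Packing and doubling in metric spaces with curvature bounded above}, Math. Z. 300 (2022).
\bibitem{CS2} N. Cavallucci and A. Sambusetti, \emph{Discrete groups of packed, non-positively curved, Gromov hyperbolic metric spaces}, Geom. Dedicata 218 (2024).
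\bibitem{Ce} P. Centore, \emph{Volume forms in Finsler spaces}, Houston J. Math. 25 (1999).
\bibitem{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013).
\bibitem{DL} D. Descombes and U. Lang, \emph{Convex geodesic bicombings and hyperbolicity}, Geom. Dedicata 177 (2015).
\bibitem{FG1} T. Fujioka and S. Gu, \emph{Topological regularity of Busemann spaces of nonpositive curvature}, arXiv:2504.14455.
\bibitem{FG2} T. Fujioka and S. Gu, \emph{Geodesically complete Busemann spaces of nonpositive curvature}, arXiv:2612.16269.
\bibitem{HHP} T. Haettel, N. Hoda and H. Petyt, \emph{$\ell^p$ metrics on cell complexes}, J. Lond. Math. Soc. (2025).
\bibitem{Ki} B. Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).
\bibitem{Kl} B. Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).
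\bibitem{LiN} N. Li and A. Naber, \emph{Quantitative estimates on the singular sets of Alexandrov spaces}, Peking Math. J. 3 (2020).
\bibitem{LN} A. Lytchak and K. Nagano, \emph{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. 29 (2019).
\bibitem{MT} V.~S. Matveev and M. Troyanov, \emph{The Binet--Legendre metric in Finsler geometry}, Geom. Topol. 16 (2012).
\bibitem{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).
\bibitem{OT} Y. Otsu and H. Tanoue, \emph{The Riemannian structure of Alexandrov spaces with curvature bounded above}, preprint, 1999.
\bibitem{Pe} G. Perelman, \emph{DC structure on Alexandrov space}, preprint, 1994.
\end{thebibliography}

\end{document}
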